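# Weil sums of binomials in large characteristic: Helleseth's conjecture, planar monomials, and the Upper Bound Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every degree $n$, we prove three conjectures on power maps of $\mathbb F_{p^n}$ for all but finitely many primes $p$, with no restriction on the exponent. They are Helleseth's three-valued conjecture, the Dembowski–Ostrom conjecture for monomials, and the Upper Bound Conjecture of Katz, Langevin, Lee and Sapozhnikov.

## 1. Introduction

Let $F$ be the field with $q=p^n$ elements, let $N=q-1$, and let $\psi$ be the canonical additive character of $F$. For a positive integer $d$ put
$$W(u)=\sum_{x\in F}\psi(x^d+ux),\qquad V=\min_{u\in F}\operatorname{val}_p W(u).$$
When $\gcd(d,N)=1$, the numbers $W(u)-1$ with $u\ne0$ are the cross-correlation values of two m-sequences. The exponent $d$ is *degenerate* over $F$ if it is a power of $p$ modulo $N$.

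**Helleseth's conjecture** [H], from 1976, says that if $n$ is a power of 2 and $\gcd(d,N)=1$, then $W$ does not take exactly three values on $F^\times$. Katz proved it for $p=2$ [K1] and $p=3$ [K2]. Aubry, Katz and Langevin [AKL] excluded value sets of the form $\{0,\pm a\}$. For $p\ge5$ and $n\ge4$ the conjecture has remained open [HL, Open Problem 1].

**The Dembowski–Ostrom conjecture for monomials** (see [DO, BB]) concerns *planar* monomials: those $x^d$ for which $(x+1)^d-x^d$ permutes $F$. It says that for $p>3$ they all have $d\equiv p^i+p^j \pmod N$. It is known for $n\le4$ [J, C, BCV, CL], for $n$ a power of 2 with $p>5$ [BB], and for $q\ge(d-1)^4$ [Z].

**The Upper Bound Conjecture** [KLLS, Conjecture 6.1] concerns nondegenerate $d$ prime to $N$. It says that $V\le\frac{\ell+1}{2\ell}n$ if $\ell$ is the least odd prime factor of $n$. That paper shows that this value is attained, and proves $V\le 2n/3$.

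**Main Theorem.** *For every $n$ there is a number $p_0(n)$ such that the following hold for every prime $p\ge p_0(n)$ and every $d$.*

**A.** *If $n$ is a power of 2 and $\gcd(d,N)=1$, then $W$ does not take exactly three values on $F^\times$.*

**B.** *The monomial $x^d$ is planar on $F$ if and only if $d\equiv p^i+p^j\pmod N$ with $n/\gcd(n,i-j)$ odd.*

**C.** *Let $d$ be nondegenerate and prime to $N$, and suppose $V>n/2$. Then $n$ has a divisor $e$ such that $n/e$ is odd and greater than 1, $d$ is degenerate over $\mathbb F_{p^e}$, and $V\le(n+e)/2$. In particular, the Upper Bound Conjecture holds for $F$.*

The proof uses compactness and gives no explicit $p_0(n)$. It does not settle the conjectures for the finitely many remaining primes in each degree.

Stickelberger's theorem attaches to $(p,d)$ a finite subgroup of a $2n$-dimensional torus. Along a sequence of counterexamples these subgroups converge to a closed subgroup, which we analyse using Frobenius symmetry. For A we also show that $W$ is nonzero too often to be three-valued.

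The passage to a limit subgroup is in the spirit of Lawrence [Law]. Lemma 3.1 constructs what is called a non-splitting flag in the theory of $A$-discriminants (compare [DFS]). Lemma 6.2 is a $b$-function computation built on the Horn–Kapranov parametrization [Kap]. No results from these three papers are assumed.

## 2. The limit group

### 2.1 Digits

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\{t\}\in[0,1)$ be the fractional part. Vectors are indexed by $\mathbb Z/n$. We write $\Sigma a$ for the sum of the entries of $a$, $\mathbf 1$ for the all-ones vector, and $\mathbf e_i$ for the unit vectors. Inequalities between vectors are entrywise.

Identify $\mathbb Z^n$ with the ring $R=\mathbb Z[\sigma]/(\sigma^n-1)$, and treat $\mathbb Q^n$ and $\mathbb R^n$ likewise. Thus $(ax)_l=\sum_i a_{l-i}x_i$. The ring $R$ acts on $\mathbb T^n$, and $a\mapsto a(p)$ is a ring homomorphism $R\to\mathbb Z/N$.

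For $j\in\mathbb Z/N$ define $\theta(j)\in\mathbb T^n$ by $\theta(j)_l=p^{n-1-l}j/N$. Then $\theta(a(p)j)=a\,\theta(j)$. If $j\neq0$, no coordinate of $\theta(j)$ vanishes. For $a\in R$,
$$\theta(a(p))_l\equiv\frac{a_lp^{n-1}+a_{l-1}p^{n-2}+\dots+a_{l-n+1}}{N}\pmod 1. \tag{1}$$
Hence the $l$-th base-$p$ digit of $j\in[0,N)$ is
$$p\{\theta(j)_l\}-\{\theta(j)_{l-1}\}. \tag{2}$$

Call $(x,y)\in\mathbb T^n\times\mathbb T^n$ *generic* if none of its coordinates is zero. Define its *height* by
$$h(x,y)=\sum_l\big(\{x_l\}+\{-y_l\}\big).$$
The height is continuous at generic points.

Put $P(j)=(\theta(j),\theta(dj))$. Let $z(j)\in\mathbb Z^{2n}$ list the digits of $j$ and then those of $-dj$. By (2), $\Sigma z(j)=(p-1)h(P(j))$. For $\gcd(d,N)=1$, Stickelberger's theorem gives [KLLS, Lemma 2.9]
$$V=\min_{j\ne0}h(P(j)). \tag{3}$$

### 2.2 Passing to the limit

Fix $n$ and $k\in\{1,2\}$. Consider a sequence of pairs $(p,d)$ with
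$$p\to\infty,\qquad \gcd(d,N)\le2,\qquad d\equiv k\pmod{p-1}.$$
Assertions below hold for all large $p$ in the sequence. Implied constants may depend on the sequence, but not on $p$.

Let $L_p=\{(a,b)\in R^2: d\,a(p)+b(p)=0\}$. After passing to a subsequence, each element of the countable set $R^2$ is either eventually in $L_p$ or eventually outside it. The elements eventually in $L_p$ form an $R$-module $L$. It is finitely generated, so $L\subseteq L_p$ for large $p$. Define
$$G=\{(x,y)\in\mathbb T^n\times\mathbb T^n: ay+bx=0\text{ for all }(a,b)\in L\}.$$

**Lemma 2.1.**

1. *All the points $P(j)$ lie in $G$, and each nonempty open subset of $G$ contains one of them when $p$ is large. So a fixed lower bound for $h$ at the generic points $P(j)$ holds at all generic points of $G$.*
2. *$L$ has no nonzero element of the form $(a,0)$ or $(0,b)$. Both projections $G\to\mathbb T^n$ are onto.*
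3. *$\Sigma y=k\,\Sigma x$ on $G$, and $k\,\Sigma a+\Sigma b=0$ on $L$.*

*Proof.* The characters of $\mathbb T^{2n}$ are the maps $(x,y)\mapsto(ay+bx)_0$. Such a character kills every $P(j)$ exactly when $(a,b)\in L_p$, and kills $G$ exactly when $(a,b)\in L$. By Weyl's criterion the points $P(j)$ equidistribute in $G$. This proves 1.

A fixed nonzero $a\in R$ has $2a(p)\neq0$ for large $p$. This and duality give 2.

Finally, $\mathbf 1(p)=N/(p-1)$, so $(\mathbf 1,-k\mathbf 1)\in L$. This gives the first statement of 3. The second follows by reducing $d\,a(p)+b(p)=0$ modulo $p-1$. ∎

The Lie algebra of $G$ is rational and $\sigma$-stable, and it projects onto each factor $\mathbb R^n$. Since $\mathbb Q[\mathbb Z/n]$ is semisimple, there is $M\in\mathbb Q^n$ such that
$$(x,Mx)\bmod 1\in G\quad\text{for all }x\in\mathbb R^n.$$
By Lemma 2.1(3), $\Sigma M=k$.

Let $K=\{\kappa:(0,\kappa)\in G\}$. Call $\kappa\in K$ *free* if none of its coordinates is zero. If $\dim K>0$, then by $\sigma$-invariance every coordinate is nonconstant on the identity component of $K$, so almost every point of $K$ is free. Consequently, if $K$ has no free point, then $K$ is finite, the Lie algebra of $G$ is the graph of $M$, and $M$ is invertible.

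**Lemma 2.2.**

1. *Suppose that $h\ge n/2$ at all generic points of $G$, and that $\kappa\in K$ is free. Then $k=1$ and $\sum_l\{-\kappa_l\}=n/2$. For small $\eta>0$, the point $(\eta\mathbf 1,\kappa+\eta\mathbf 1)\in G$ is generic of height $n/2$.*
2. *If $K$ has no free point and $M\in R$, then $d\equiv M(p)\pmod N$.*

*Proof.* The generic points $(\eta\mathbf 1,\pm\kappa+k\eta\mathbf 1)$ of $G$ have heights $\sum_l\{\mp\kappa_l\}-(k-1)n\eta$. These add up to $n-2(k-1)n\eta$, which gives 1.

For 2, the group $G$ contains $P(1)-(\theta(1),M\theta(1))=(0,\theta(d-M(p)))$. The second component would be free if $d\not\equiv M(p)$. ∎

**Blocks.** Call a vector indexed by $\mathbb Z/\nu$ *connected* if its support lies in no coset of a proper subgroup. Replacing $d$ by $dp^c$ changes neither $W$ nor planarity, and it replaces $M$ by $\sigma^cM$. We may therefore arrange that
$$M=M^*(\sigma^e),\qquad n=e\nu,$$
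with $M^*\in\mathbb Q[\mathbb Z/\nu]$ connected. The map $x\mapsto Mx$ then splits into $e$ copies of multiplication by $M^*$, one on each residue class of indices modulo $e$. We call these copies *blocks*. The height of a point is the sum of the heights of its blocks.

## 3. Three lemmas on circulants

In this section vectors are indexed by $\mathbb Z/\nu$.

**Lemma 3.1.** *Let $M$ be real and connected, with $\Sigma M=1$. There is an ordering $i_1,\dots,i_\nu$ of $\mathbb Z/\nu$ such that, with $C_s=\{i_1,\dots,i_s\}+\operatorname{supp}M$,*
$$o_s:=\sum_{l\in C_{s-1}}M_{l-i_s}>0\qquad(2\le s\le\nu).$$

*Proof.* Let $I$ be the set of indices chosen so far, nonempty and proper, and let $C=I+\operatorname{supp}M$. Connectedness gives $\#C>\#I$. The numbers $\sum_{l\in C}M_{l-i}$, for $i\in\mathbb Z/\nu$, add up to $\#C$. Those with $i\in I$ equal 1. So one with $i\notin I$ is positive. ∎

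Put $C_0=\emptyset$ and $o_1=0$. For $l\in C_s\setminus C_{s-1}$, the form $(Mx)_l$ involves $x_{i_s}$ but none of $x_{i_1},\dots,x_{i_{s-1}}$. Moreover,
$$\sum_{l\in C_s\setminus C_{s-1}}M_{l-i_s}=1-o_s. \tag{4}$$

**Lemma 3.2.** *Let $M$ be rational and connected, with $\Sigma M=1$. Then some generic point $(x,Mx)\bmod 1$ has height at most $\lfloor(\nu+1)/2\rfloor$.*

*Proof.* Let $B(t)=\{t\}-\frac12$. Then $h(x,Mx)=\nu+\sum_s\Phi_s$, where
$$\Phi_s=B(x_{i_s})+\sum_{l\in C_s\setminus C_{s-1}}B(-(Mx)_l)$$
depends only on $x_{i_s},\dots,x_{i_\nu}$.

As a function of $t=x_{i_s}$, $\Phi_s$ is periodic with mean zero. By (4) it is congruent to $o_st+\text{const}$ modulo 1. Let $c$ be its infimum over those $t$ for which no argument of $B$ is an integer. Then $\Phi_s-c\ge\{\Phi_s-c\}$ for these $t$. For $s\ge2$ the right side has mean $\frac12$, so $c\le-\frac12$. For $s=1$ we have $c\le0$.

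Choosing $x_{i_\nu},\dots,x_{i_1}$ in that order gives generic points of height at most $(\nu+1)/2+\varepsilon$, for any $\varepsilon>0$. The height is an integer because $\Sigma M=1$. ∎

**Lemma 3.3.** *Let $m$ have all its entries in $\frac12+\mathbb Z$, with $t$ and $-t$ occurring equally often for each $t>\frac12$. Suppose that*
$$\sum_{b\in S}\lambda_b(1+\sigma^b)m\ge0,$$
*where $\lambda_b>0$ and $\sum\lambda_b=1$. Then for each $b\in S$, all entries of $(1+\sigma^b)m$ are 0 or 1.*

*Proof.* We first show, by descending induction on $t>\frac12$, that for each $b\in S$
$$(\sigma^bm)_l=t\iff m_l=-t.$$
Suppose $m_l=-t$. By induction no $(\sigma^bm)_l$ exceeds $t$. Their weighted average is at least $t$, so they all equal $t$. The converse follows by counting. The same argument shows that $m_l=-\frac12$ implies $(\sigma^bm)_l=\frac12$.

Let $m^\pm$ be obtained from $\pm m$ by replacing all entries $\le\frac12$ by zero. We have shown that $\sigma^bm^+=m^-$ for $b\in S$. Hence $g=\sigma^bm^-$ is independent of $b\in S$, since $\sigma^bm^-=\sigma^{b+b'}m^+=\sigma^{b'}m^-$.

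Where $g_l>0$, every $(\sigma^bm)_l$ equals $-g_l$, so $m_l\ge g_l$. Thus $m^+\ge g$. The two vectors have the same sum, so $m^+=g$.

It follows that $(1+\sigma^b)m$ vanishes wherever $m_l\ne\frac12$, and that $(\sigma^bm)_l=\pm\frac12$ wherever $m_l=\frac12$. ∎

We obtain the weights $\lambda_b$ from the minimax theorem, in the following form.

**(MM)** *If finitely many vectors $A_b$ satisfy $\max_b(A_bx)_0\ge0$ for all $x\ge0$, then some convex combination of them is $\ge0$.*

## 4. Proof of C

If $d\not\equiv1\pmod{p-1}$, then $V\le n/2$ by [KLLS, Theorem 1.1(iii)]. So if C fails for arbitrarily large $p$, there is a sequence of counterexamples with $k=1$. The numbers $V$ are then integers in $(n/2,n]$, and we may assume that $V$ is constant.

By (3) and Lemma 2.1, $h\ge V$ at all generic points of $G$. By Lemma 2.2(1), $K$ has no free point.

Decompose $M$ into $e$ blocks of size $\nu$. If $\nu=1$, then $M=1$, and $d$ is degenerate by Lemma 2.2(2). So $\nu>1$. Applying Lemma 3.2 in each block gives
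$$n/2<V\le e\lfloor(\nu+1)/2\rfloor.$$
Hence $\nu$ is odd and $V\le(n+e)/2$.

Finally, let $j=N/(p^e-1)$. Then $\theta(j)$ lifts to a real vector $x$ of period $e$, and $Mx=x$. So $\theta((d-1)j)\in K$. As $K$ has no free point, $(d-1)j=0$, that is, $d\equiv1\pmod{p^e-1}$. Thus the pairs in the sequence are not counterexamples when $p$ is large. ∎

## 5. Proof of B

The monomial $x^{p^i+p^j}$ is planar exactly when $n/\gcd(n,i-j)$ is odd [CM]. It remains to show that in any sequence of planar monomials with $p\to\infty$, some exponent is congruent to $p^i+p^j$.

Let $x^d$ be planar. Since $(x+1)^d=x^d$ has exactly one solution, $\gcd(d,N)=2$. Restriction to $\mathbb F_p$ gives $d\equiv2\pmod{p-1}$ [J]. The degree bound of Beierle and Beyne [BB, §1] says that the digit sum of $dj \bmod N$ exceeds that of $j$ by at most $n(p-1)/2$. Thus $h(P(j))\ge n/2$ whenever $P(j)$ is generic.

Form $G$ with $k=2$. By Lemma 2.2(1), $K$ has no free point. So $M$ is invertible, and by Lemma 2.2(2) it suffices to prove that $M^*$ is a sum of two powers of $\sigma$.

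We now work in one block. Repeating a point in every block shows that its generic points have height at least $\nu/2$. Let $\mu=(M^*)^{-1}$. This vector is connected, because its inverse is, and $\Sigma\mu=\frac12$.

For $u\notin\frac12+\mathbb Z$, let $\langle u\rangle$ be the representative of $u$ modulo 1 in $(-\frac12,\frac12)$. The height inequality at the point $(\frac12\mathbf 1-\mu t,\ \mathbf 1-t)$ reads
$$\sum_l\langle(\mu t)_l\rangle\le\sum_i\{t_i\}. \tag{5}$$
This holds for all $t\in\mathbb R^\nu$ such that no $(\mu t)_l$ is in $\frac12+\mathbb Z$. Integer coordinates $t_i$ are allowed, by right continuity.

**Step 1.** *Among the entries of $\mu$, each $c>0$ occurs as often as $-c$, except that $\frac12$ occurs once more than $-\frac12$.*

The function $f(\tau)=\sum_l\langle\mu_l\tau\rangle$ is odd. Taking $t=\pm\tau\mathbf e_0$ in (5) gives $\{\tau\}-1\le f(\tau)\le\{\tau\}$ outside a discrete set. Also $f(\tau)\equiv\tau/2\pmod 1$. These conditions force $f(\tau)=\langle\tau/2\rangle$.

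The functions $\tau\mapsto\langle c\tau\rangle$, for $c>0$, are linearly independent: in any finite family, the one with largest $c$ has the first positive jump. Step 1 follows.

**Step 2.** *All entries of $\mu$ lie in $\frac12+\mathbb Z$.*

By Step 1, the sign vector of $\mu$ has sum 1. Apply Lemma 3.1 to this sign vector. Choose $\xi\in\mathbb R^\nu$ with positive entries $\xi_{i_1},\xi_{i_2},\dots$ that decrease sufficiently fast. The signs $\epsilon_l=\operatorname{sgn}(\mu\xi)_l$ are then nonzero. By (4), and because $o_s$ is a positive integer for $s\ge2$,
$$\sum_l\epsilon_l=\sum_s(1-o_s)\le1.$$

For $a\in\mathbb Z^\nu$ put
$$T(a)=\{l:(\mu a)_l\in\tfrac12+\mathbb Z\},\qquad g(a)=\sum_{l\in T(a)}\epsilon_l,\qquad \phi(a)=\sum_{l\notin T(a)}\langle(\mu a)_l\rangle.$$
Apply (5) at $t=\pm a+\eta\xi$ and let $\eta\to0^+$. This gives $g(a)\ge2|\phi(a)|$. Also $\phi(a)-g(a)/2\equiv\Sigma a/2\pmod1$. Hence $g(a)\ge0$ always, and $g(a)\ge1$ when $\Sigma a$ is odd.

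Let $H$ be the least common denominator of the entries of $\mu$. It is even by Step 1. As $a$ runs over $(\mathbb Z/H)^\nu$, each $(\mu a)_l$ is uniformly distributed on $\frac1H\mathbb Z/\mathbb Z$. Averaging $g$ gives
$$\frac12\le\frac1H\sum_l\epsilon_l\le\frac1H.$$
So $H=2$ and $\sum\epsilon_l=1$, and $g(a)$ is 1 for $\Sigma a$ odd and 0 otherwise. Therefore
$$\sum_l\epsilon_l(-1)^{2(\mu a)_l}=(-1)^{\Sigma a}.$$
By independence of characters, some $l$ satisfies $2(\mu a)_l\equiv\Sigma a\pmod2$ for all $a$. This proves Step 2.

**Step 3.** *$M^*$ is a sum of two powers of $\sigma$.*

If $\mu$ has no negative entry, then Steps 1 and 2 give $\nu=1$ and $M^*=2$. Otherwise let $A=\max_l|\mu_l|$. Both $A$ and $-A$ occur in $\mu$. Multiplying $\mu$ by a power of $\sigma$ affects neither (5) nor the conclusion, so assume $\mu_0=-A$. Let $S=\{b:\mu_{-b}=A\}$. We claim that
$$\max_{b\in S}\big((\mu x)_0+(\mu x)_{-b}\big)\ge0\quad\text{for all }x\ge0. \tag{6}$$

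Suppose (6) fails for some $x$. Choose a real $c$ with
$$(\mu x)_0<cA<\min_{b\in S}\big(-(\mu x)_{-b}\big)$$
and with $cA\ne(\mu x)_l$ for all $l$. Put $t=\mathbf e_0/(2A)+\eta(x+c\,\mathbf e_0)$ for small $\eta>0$. Then $t\ge0$ and $\Sigma t<2$. No entry of $\mu t$ is in $\frac12+\mathbb Z$, every entry is less than $\frac12$, and $(\mu t)_0<-\frac12$. Hence
$$\sum_l\langle(\mu t)_l\rangle\ge\tfrac12\Sigma t+1>\Sigma t\ge\sum_i\{t_i\},$$
contrary to (5). This proves (6).

By (MM) and Lemma 3.3, some $(1+\sigma^b)\mu$ has all its entries in $\{0,1\}$. Its sum is 1, so it equals $\sigma^i$ for some $i$. Thus $M^*=\sigma^{-i}(1+\sigma^b)$. ∎

## 6. Proof of A

### 6.1 The shape of a counterexample

Fix a power of two $n$, and suppose there are counterexamples with $p\to\infty$. Katz [K2, Theorems 1.4–1.6 and the remark closing §4] proved that each has the following properties, where $r=\sqrt q$.

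* $n$ is even, $d\equiv1\pmod{p-1}$, and $V=n/2$.
* The three values are $0$, $\alpha r$ and $-\beta r$, where $\alpha,\beta$ are positive integers prime to $p$ and $\alpha+\beta=p^f$ with $f\ge1$.
* With $m=\alpha\beta$, the equation $X^d+(1-X)^d=c$ has $(\alpha-\beta)r+m$ solutions in $F$ if $c=1$, and either 0 or $m$ solutions otherwise.

Let $w$ be the number of $u\in F^\times$ with $W(u)\ne0$, and let $w_+$ be the number with $W(u)=\alpha r$. The standard moments $\sum W(u)=q$ and $\sum W(u)^2=q^2$ give $\alpha,\beta<r$ and
$$\alpha(\alpha+\beta)w_+=r(r+\beta),\qquad w=\frac{q-(\alpha-\beta)r}{m}\le\frac{2q}{m}\le\frac{2q}{p-1}. \tag{7}$$

**Lemma 6.1.** *$\beta\to\infty$.*

*Proof.* Otherwise $\beta$ is constant along a subsequence, and $\alpha\to\infty$ there. By (7), $\alpha$ divides $r+\beta$. So $p^{n/2}\equiv-\beta$ and $p^f\equiv\beta\pmod\alpha$, where $1\le f\le n/2$. Hence $\alpha$ divides the bounded integer $\beta^{n/2}-(-\beta)^f$, which must vanish. Thus $f=n/2$ or $\beta=1$. In the first case $\alpha\mid2\beta$. In the second case $p-1\mid\alpha\mid r+1$, so $p-1\mid2$. Both are impossible for large $p$. ∎

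Form $L,G,K,M$ with $k=1$. Then $h\ge n/2$ at generic points of $G$, and $\Sigma\lambda=0$ for all $\lambda\in L\subset\mathbb Z^{2n}$.

We bound $w$ from below using the function
$$c(j)=\sum_{u\in F^\times}\frac{W(u)}r\,u^{dj}\in F\qquad(j\in\mathbb Z/N).$$
It is a linear combination of $w$ characters of $\mathbb Z/N$. Hence **every matrix of the form $(c(j+j'))_{j,j'}$ has rank at most $w$.**

Let $\omega$ be the Teichmüller character, and let $\tau(\chi)$ denote the Gauss sum. For $j\ne0$,
$$\sum_{u\ne0} W(u)\,\omega^{dj}(u)=\tau(\omega^{-j})\,\tau(\omega^{dj}).$$
Stickelberger's congruence [Lan, Chapter 1, Theorem 2.1] says that $\tau(\omega^{-j})/\pi^{\Sigma a}$ reduces to $-1/a!$ in $F$. Here $a$ is the digit vector of $j$, $a!=\prod a_l!$, and $\pi=\zeta_p-1$. So there is a constant $c_0\ne0$ such that
$$c(j)=\begin{cases}c_0/z(j)!&\text{if }h(P(j))=n/2,\\0&\text{otherwise.}\end{cases} \tag{8}$$

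### 6.2 The case of no free point

**Lemma 6.2.** *Let $M\in\mathbb Q[\mathbb Z/\nu]$ be connected, with $\Sigma M=1$. Fix a lattice $\Lambda\subset\mathbb Z^{2\nu}$ of rank $\nu$ in the subspace $\{(a,-Ma)\}$, and fix a basis of $\Lambda$. Let $p$ be large, and let $z\in\mathbb F_p^{2\nu}$ have $\Sigma z=-\nu/2$. For $\lambda\in\Lambda$, regard*
$$Y_\lambda(\zeta)=\frac{(z+\zeta)!}{(z+\zeta+\lambda)!}$$
*as a rational function of $\zeta\in\Lambda\otimes\overline{\mathbb F}_p$. Then the $Y_\lambda$ for which $\lambda$ has basis coordinates in $[0,p/4]$ are linearly independent over $\overline{\mathbb F}_p$.*

*Proof.* Let $\mathcal K$ be the field of rational functions of $\zeta$. Consider the bilinear form
$$Q(u,v)=\sum_{i=1}^{2\nu}u_iv_i/\zeta_i$$
on $\Lambda\otimes\mathcal K$. The vector $\zeta$ is in its radical, since $\Sigma v=0$ on $\Lambda$.

*(a) $Q$ has rank $\nu-1$.* As $p$ is large, it suffices to find a nonzero minor of that size in characteristic zero. Use the ordering of Lemma 3.1 and put $v_s=(\mathbf e_{i_s},-M\mathbf e_{i_s})$. Let $\Omega_s$ consist of coordinate $i_s$ in the first half and the coordinates $C_s\setminus C_{s-1}$ in the second half. Then $v_s$ is supported on $\Omega_1\cup\dots\cup\Omega_s$ and has no zero entry on $\Omega_s$.

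Take $\zeta=\sum t_sv_s$, with all ratios $t_s/t_{s+1}\to\infty$. Then
$$t_s\,Q(v_s,v_{s'})\to\sum_{i\in\Omega_s}(v_{s'})_i.$$
The limit is 0 for $s'<s$, and by (4) it is $o_s$ for $s'=s$. So the minor on the indices $2,\dots,\nu$ is nonzero.

*(b) The relation among the monomials $\zeta^{-\lambda}$.* Map the Laurent polynomial ring $\overline{\mathbb F}_p[\Lambda]$ to $\mathcal K$ by $\varphi([\lambda])=\zeta^{-\lambda}=\prod_i\zeta_i^{-\lambda_i}$. The directional derivatives are
$$\partial_v\zeta^{-\lambda}=-Q(\lambda,v)\,\zeta^{-\lambda}.$$
By (a), the image of $\varphi$ has transcendence degree at least $\nu-1$. It consists of homogeneous functions of degree 0, so its transcendence degree is exactly $\nu-1$. Hence $\ker\varphi$ is generated by one irreducible element $\Delta=\sum\Delta_\lambda[\lambda]$.

Put $U=\sum\Delta_\lambda\zeta^{-\lambda}\lambda\in\Lambda\otimes\mathcal K$. Differentiating $\varphi(\Delta)=0$ shows that $U$ is in the radical of $Q$. So $U=\gamma\zeta$, where $\gamma\in\mathcal K$ is homogeneous of degree $-1$.

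We claim that $\gamma\ne0$. Otherwise, for each basis coordinate $\ell$ on $\Lambda$, the element $\Delta$ divides $\sum\ell(\lambda)\Delta_\lambda[\lambda]$. Comparing Newton polytopes shows that the quotient is constant. So all exponents of $\Delta$ are congruent modulo $p\Lambda$. Then $\Delta$ is a unit times a $p$-th power, which contradicts irreducibility.

*(c) The leading term.* Let $\overline{\mathbb F}_p[\Lambda]$ act on $\mathcal K$ by
$$([\lambda]*g)(\zeta)=Y_\lambda(\zeta)\,g(\zeta+\lambda).$$
This is an action because $Y_{\lambda+\lambda'}(\zeta)=Y_\lambda(\zeta)Y_{\lambda'}(\zeta+\lambda)$.

Expand rational functions at infinity in homogeneous components of decreasing degree. If $g=g_a+g_{a-1}+\cdots$, then
$$g(\zeta+\lambda)=g_a+(g_{a-1}+\partial_\lambda g_a)+\cdots.$$
Also
$$Y_\lambda=\zeta^{-\lambda}\Big(1-\sum_i\frac{(z_i+\frac12)\lambda_i}{\zeta_i}-\frac12Q(\lambda,\lambda)+\cdots\Big).$$
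Since $\varphi(\Delta)=0$, the component of $\Delta*g$ of degree $a$ vanishes. The component of degree $a-1$ is
$$\partial_Ug_a-g_a\sum_i\frac{(z_i+\frac12)U_i}{\zeta_i}+\frac12\,g_a\operatorname{div}U,$$
because $\operatorname{div}U=\sum\Delta_\lambda\partial_\lambda\zeta^{-\lambda}=-\sum\Delta_\lambda Q(\lambda,\lambda)\zeta^{-\lambda}$. Euler's identity gives $\partial_Ug_a=a\gamma g_a$ and $\operatorname{div}(\gamma\zeta)=(\nu-1)\gamma$. So this component equals
$$\Big(a-\Sigma z-\nu+\frac{\nu-1}2\Big)\gamma g_a=\Big(a-\frac12\Big)\gamma g_a. \tag{9}$$

Now let $\Theta=\sum\Theta_\lambda[\lambda]\ne0$ be supported on the box in the statement. Write $\Theta=\Delta^s\Gamma$ with $\varphi(\Gamma)\ne0$. Widths of Newton polytopes add under multiplication, so $s\le p/4$. The leading component of $\Gamma*1$ is $\varphi(\Gamma)$, of degree 0. By (9), the component of $\sum\Theta_\lambda Y_\lambda=\Theta*1$ of degree $-s$ is
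$$\varphi(\Gamma)\,\gamma^s\prod_{i=0}^{s-1}\Big(-i-\frac12\Big).$$
This is nonzero because $2s-1<p$. ∎

**Proposition 6.3.** *If $K$ has no free point, then $w\gg q$.*

*Proof.* Decompose $M$ into $e$ blocks of size $\nu$. A three-valued exponent is nondegenerate, so $\nu>1$ by Lemma 2.2(2). Thus $\nu$ is even. By Lemma 3.2 and the bound $h\ge n/2$, some generic point of $G$ has height exactly $\nu/2$ in every block. The block heights are locally constant there, because the Lie algebra of $G$ is the graph of $M$.

Choose $P(j_0)$ close to this point, and put $z=z(j_0)$. The entries of $z/p$ stay bounded away from 0 and 1. By (2), the entries of $z$ in each block add up to $(p-1)\nu/2\equiv-\nu/2\pmod p$.

The lattice $L$ has rank $n$ and lies in $\{(a,-Ma)\}$. It therefore contains $\Lambda^e$ for some lattice $\Lambda$ as in Lemma 6.2, applied to $M^*$. Use the resulting basis coordinates on $\Lambda^e$.

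Fix a small $\varepsilon>0$, and then a much smaller $\eta>0$. Let $\zeta,\lambda\in\Lambda^e$ have coordinates in $[0,\varepsilon p]$ and $[0,\eta p]$ respectively. If $\zeta+\lambda=(a,b)$, then $z+\zeta+\lambda$ is the digit vector $z(j_0+a(p))$, and it has the same sum as $z$. By (8), the matrix
$$\big(1/(z+\zeta+\lambda)!\big)_{\zeta,\lambda}$$
has rank at most $w$.

A dependence among its columns gives a relation $\sum\Theta_\lambda Y_\lambda(\zeta)=0$ at every $\zeta$ in our grid. Here $Y_\lambda$ is the product over the blocks of the functions in Lemma 6.2. Let $T=O(\eta p)$ bound the absolute values of the entries of all the $\lambda$. Multiplying the relation by $\prod_i\prod_{t=1}^T(z_i+\zeta_i+t)$ gives a polynomial of degree at most $2nT<\varepsilon p$. It vanishes on the grid, so it is zero.

Different blocks involve disjoint sets of variables, so the products $Y_\lambda$ are linearly independent by Lemma 6.2. Thus the columns are independent, and $w\ge(\eta p)^n$. ∎

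### 6.3 The case of a free point

**Proposition 6.4.** *If $K$ has a free point and $\delta=\dim K$, then $w\gg p^{n-\delta}$.*

*Proof.* Let $\kappa$ be free, and write $\|\cdot\|$ for the sup norm. Fix $0<\varepsilon<1/(10n)$ such that each $\kappa_l$ is at distance more than $3\varepsilon$ from $0$. The lattice $L$ has rank $2n-\dim G=n-\delta$. By Lemma 2.1(2), an element $(a,b)\in L$ is determined by $a$, and $\|b\|\ll\|a\|$.

For a small $\eta>0$, choose $P(j_0)$ within $\eta/2$ of $(\eta\mathbf 1,\kappa+\eta\mathbf 1)$. Its height is an integer, so it equals $n/2$ by Lemma 2.2(1).

Order $\mathbb Z^n$ first by the sum of the entries and then lexicographically. Among the vectors in $z(j_0)+L$ whose first half is $\ge0$, let $z^*$ have the least first half. That half has sum $O(\eta p)$. So for small enough $\eta$,
$$\|z^*-(0,p\{-\kappa\})\|\le\varepsilon p.$$

For $\lambda\in L$ with $\|\lambda\|\le\varepsilon p$, write $z^*+\lambda=(a,b)$ and put $j_\lambda=a(p)$. Then $b$ is the digit vector of $-dj_\lambda$, we have $\|a\|\le2\varepsilon p$, and $\Sigma a+\Sigma b=(p-1)n/2$. There are two possibilities.

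* If $a\ge0$, then $(a,b)=z(j_\lambda)$, and $c(j_\lambda)\ne0$ by (8).
* If some $a_l<0$, then (1) gives $\{\theta(j_\lambda)_l\}\ge1-3\varepsilon$. Hence $h(P(j_\lambda))\ge1-3\varepsilon+n/2-3n\varepsilon>n/2$, and $c(j_\lambda)=0$.

By minimality of $z^*$, the second possibility holds whenever the first half of $\lambda$ precedes 0 in our order. So the matrix $(c(j_{\lambda-\lambda'}))$, indexed by the elements $\lambda,\lambda'\in L$ of norm at most $\varepsilon p/2$, is triangular with nonzero diagonal. Its size is $\gg p^{n-\delta}$, and its rank is at most $w$. ∎

Comparing Propositions 6.3 and 6.4 with (7), we conclude that
$$\delta=\dim K\ge1\qquad\text{and}\qquad m\ll\rho:=p^\delta. \tag{10}$$

**Proposition 6.5.** *The number $\delta$ divides $n/2$. After multiplying $d$ by a power of $p$, there are odd positive integers $a,b$ with*
$$d(1+\rho^b)\equiv1+\rho^a\pmod N.$$

*Proof.* *(a) Determination of $K$.* Let $\chi_l:K\to\mathbb T$ be the coordinate maps, which are onto. By Lemma 2.2(1), $\sum_l(\{\chi_l\}-\frac12)=0$ almost everywhere on $K$. Hence, in $L^2(K)$,
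$$\sum_l\sum_{t\ne0}\frac{e^{2\pi it\chi_l}}{t}=0.$$
The differentials of the $\chi_l$ all have the same nonzero Euclidean norm, by $\sigma$-invariance. So $t\chi_l=\chi_0$ forces $t=\pm1$. The term $e^{2\pi i\chi_0}$ must cancel, and therefore some $\chi_l$ equals $-\chi_0$.

Thus $(1+\sigma^s)K=0$ for some $s$, and $s\not\equiv0\pmod n$ because $\dim K>0$. Put $g=\gcd(s,n)$. Since $n$ is a power of 2, $g$ divides $n/2$ and is congruent modulo $n$ to an odd multiple of $s$. So $(1+\sigma^g)K=0$.

The kernel of $1+\sigma^g$ on $\mathbb T^n$ is a connected torus of dimension $g$. Its Lie algebra has no proper nonzero rational $\sigma$-stable subspace, since $X^g+1$ is irreducible over $\mathbb Q$. Hence $g=\delta$ and
$$K=\ker(1+\sigma^\delta).$$
Since $M\bmod 1$ lies in $K$, it follows that $(1+\sigma^\delta)M\in R$.

*(b) A nonnegative step function.* Let $\nu=n/\delta$ and $Z=\delta\mathbb Z/n\mathbb Z$. Let $Z_+$ and $Z_-$ be the sets of even and odd multiples of $\delta$. Let $\epsilon$ be the vector equal to $\pm1$ on $Z_\pm$ and to 0 elsewhere. It lies in the Lie algebra of $K$. For $x\in\mathbb R^n$ and $t\in\mathbb R$ put
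$$g_x(t)=\#\{l\in Z_+:t>-(Mx)_l\}-\#\{l\in Z_-:t>(Mx)_l\}.$$
We ignore the finitely many breakpoints $t$. This step function has compact support, and its integral is $\sum_{l\in Z}(Mx)_l$.

Let $\kappa\in K$ be 0 on $Z$ and $\frac12$ elsewhere. If all entries of $x$ are positive, then $(\eta x,\ \kappa+\eta(Mx+t\epsilon))$ is a generic point of $G$ for small $\eta>0$. Its height tends to $n/2+g_x(t)$ as $\eta\to0$. By continuity in $x$, we get
$$g_x\ge0\quad\text{for all }x\ge0. \tag{11}$$

Taking $x=\mathbf e_i$ and integrating shows that $M$ has nonnegative sum on each coset of $Z$. These sums are integers, since $(1+\sigma^\delta)M\in R$, and their total is 1. After multiplying $d$ by a power of $p$, the sum is 1 on $Z$ and 0 on the other cosets.

The breakpoints of $g_{\mathbf e_0}$ are all congruent modulo 1, and its integral is 1. By (11), it is the indicator function of an interval of length 1. We may add any rational multiple of $\epsilon$ to $M$, which translates this interval. So assume that the interval is $(-\frac12,\frac12)$. Then the entries of $M$ on $Z$ lie in $\frac12+\mathbb Z$. For $t>\frac12$ there is no jump at $t$ or $-t$, so $t$ and $-t$ occur equally often among these entries.

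*(c) The relation.* By (11), $\max_{l\in Z_-}(Mx)_l\ge-(Mx)_0$ for all $x\ge0$. By (MM), there are positive weights $\lambda_s$ on a subset $S\subseteq Z_-$, with sum 1, such that
$$\sum_{s\in S}\lambda_s(1+\sigma^s)M\ge0.$$

On a coset other than $Z$, this vector has sum zero, so it vanishes. There $-M$ is an average of the vectors $\sigma^sM$, all of which have the same Euclidean norm as $-M$. By strict convexity, $(1+\sigma^s)M=0$ on that coset for every $s\in S$.

On $Z$ we apply Lemma 3.3. Altogether, for $s\in S$,
$$(1+\sigma^s)M=\sigma^i+\sigma^{i'}\quad\text{with }i,i'\in Z.$$
Multiplying by $\epsilon$ shows that $i-i'\in Z_-$. Since $1+\sigma^s$ kills $K$, the identity $(1+\sigma^s)y=(\sigma^i+\sigma^{i'})x$ holds on all of $G$. Applying it to $P(1)$ gives $d(1+p^s)\equiv p^i+p^{i'}\pmod N$, which proves the proposition. ∎

### 6.4 End of the proof

We have $q=\rho^\nu$, where $\nu\ge2$ is a power of 2.

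Suppose first that $\nu=2$. Proposition 6.5 gives $d\equiv1\pmod{r-1}$. Summing over the $r+1$ one-dimensional $\mathbb F_r$-subspaces of $F$ yields
$$W(u)=r\big(\#\{x\in F^\times/\mathbb F_r^\times:\operatorname{Tr}_{F/\mathbb F_r}(x^d+ux)=0\}-1\big)\ge-r.$$
So $\beta=1$, contrary to Lemma 6.1.

Now suppose that $\nu\ge4$. Put $A=1+\rho^b$ and $A'=1+\rho^a$, so that $(s^A)^d=s^{A'}$ for $s\in F$. Since $b$ is odd and $\nu$ is a power of 2, $\gcd(A,N)=\rho+1$.

Let $s\in F\setminus\mathbb F_{\rho^2}$ and $x=s^A$. The group of unitary $2\times2$ matrices $g$ over $\mathbb F_{\rho^2}$ has order $\rho(\rho+1)(\rho^2-1)$, and the pairs $(s_1,s_2)=(s,1)g$ are distinct. Both $t\mapsto t^{\rho^a}$ and $t\mapsto t^{\rho^b}$ act on $\mathbb F_{\rho^2}$ as conjugation. Hence
$$s_1^A+s_2^A=s^A+1,\qquad s_1^{A'}+s_2^{A'}=s^{A'}+1.$$
Put $x_i=s_i^A$. At most $(\rho+1)^2$ pairs $(s_1,s_2)$ give the same $(x_1,x_2)$. So there are at least $\rho(\rho-1)$ solutions of
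$$x_1+x_2=x+1,\qquad x_1^d+x_2^d=x^d+1.$$

By (10), $\rho(\rho-1)>m$ for large $p$. If $x\ne-1$, dividing by $x+1$ shows that the equation $X^d+(1-X)^d=(x^d+1)/(x+1)^d$ has more than $m$ solutions. By §6.1, this forces $(x+1)^d=x^d+1$. The same identity holds for $x=-1$, since $d$ is odd.

So $-x$ solves $X^d+(1-X)^d=1$ for every such $x$. Counting these solutions gives
$$\frac{q-\rho^2}{\rho+1}\le(\alpha-\beta)r+m\le\alpha r+m.$$
By (10) and Lemma 6.1, $m\ll\rho$ and $\alpha=m/\beta=o(\rho)$. Also $r\le q/\rho^2$, since $\nu\ge4$. The right side is therefore $o(q/\rho)$, while the left side is asymptotic to $q/\rho$. This contradiction proves A. ∎
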